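\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\h}{\mathbf h}
\newcommand{\Inc}{\mathrm{Inc}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\varepsilon}

\title{The isomorphism problem for relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the isomorphism problem for all groups that are hyperbolic relative to
virtually polycyclic subgroups, with no restriction on torsion or on splittings.
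More generally, let $\cC$ be a class of infinite finitely presented groups in which
orders of subgroups can be computed (for torsion-free groups this only asks for a
solution to the word problem). We prove that the isomorphism problem is solvable for
relatively hyperbolic pairs with peripheral subgroups in $\cC$ if and only if the
isomorphism problem and the mixed Whitehead problem are solvable in $\cC$. The main
tool is an effective form of the Bestvina--Paulin argument.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Dehn's \emph{isomorphism problem} for a class of groups asks for an algorithm that
reads two finite presentations, known only to define groups of the class, and says
whether these groups are isomorphic. No algorithm works for all finitely presented
groups \cite{Ad,Ra}, and positive answers are rare. On the algebraic side, Segal
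\cite{Seg} gave one for virtually polycyclic groups. On the geometric side, Sela
\cite{Sel} treated rigid torsion-free hyperbolic groups, Dahmani and Groves
\cite{DGr} treated torsion-free groups that are hyperbolic relative to abelian
subgroups, and Dahmani and Guirardel \cite{DG11} treated all hyperbolic groups.

Two results, both based on Dehn fillings, go further among relatively hyperbolic
groups. Dahmani and Guirardel \cite{DG18} allow any residually finite peripheral
subgroups, provided that the group is rigid, meaning that it has no elementary
splitting relative to them. Dahmani and Touikan \cite{DT} allow splittings, provided
that the group is virtually torsion-free and the peripheral subgroups are nilpotent.
We prove the following.

\begin{thmA}\label{poly}
There is an algorithm that, given finite presentations of two groups that are
hyperbolic relative to virtually polycyclic subgroups, decides whether the groups are
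isomorphic.
\end{thmA}

By \cite{HK} and \cite{Bo95,Bo12}, this covers two familiar families.

\begin{corA}
The isomorphism problem is solvable for groups acting properly and cocompactly on
CAT(0) spaces with isolated flats, and for geometrically finite groups of isometries
of Hadamard manifolds of pinched negative curvature.
\end{corA}

Theorem \ref{poly} is a case of a general equivalence. A \emph{pair} $(G,\cP)$
consists of a finitely generated group $G$ and a conjugation-invariant family $\cP$ of
infinite finitely generated subgroups, called \emph{peripheral}, such that $G$ is
hyperbolic relative to a finite set $P_1,\dots,P_n$ of representatives of the
conjugacy classes in $\cP$. We allow $\cP=\emptyset$ and $\cP=\{G\}$. Isomorphisms of
pairs must send $\cP$ onto $\cP'$. A \emph{marking} of a group or a pair is a finite
sequence $\h=(h_1,\dots,h_k)$ of finite tuples of elements. The \emph{marked
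isomorphism problem} asks for an isomorphism sending each tuple $h_j$ to a conjugate of
a given tuple $h'_j$, with a conjugator that may depend on $j$. It combines the
isomorphism problem with what \cite{DT} calls the mixed Whitehead problem.

A class $\cC$ of finitely presented groups has \emph{computable orders} if an
algorithm finds the order, finite or infinite, of any finitely generated subgroup of
any group in $\cC$. For torsion-free groups this is just a uniform solution to the word
problem. A pair with peripheral subgroups in $\cC$ is given by finite presentations of
$G$ and of the $P_i$, and by words describing the inclusions.

\begin{thmA}\label{main}
Let $\cC$ be a class of infinite finitely presented groups with computable orders. The
following are equivalent.
\begin{enumerate}
\item The marked isomorphism problem is solvable in $\cC$.
\item The isomorphism problem is solvable for pairs with peripheral subgroups in $\cC$.
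\item The marked isomorphism problem is solvable for pairs with peripheral subgroups
in $\cC$.
\end{enumerate}
\end{thmA}

The idea of reducing (2) to (1) is due to Dahmani and Touikan \cite[Theorem 1.6]{DT}.
They also assume that $G$ is virtually torsion-free, that the groups in $\cC$ are
residually finite and effectively coherent, and that congruences effectively separate
the torsion in their outer automorphism groups. Theorem \ref{main} removes these four
assumptions and shows that condition (1) is necessary. They observed that the first
assumption would disappear if all hyperbolic groups were residually finite; a
counterexample to that statement has now been announced \cite{OAI}.

Along the way we obtain a result on rigid pairs that needs neither computable orders
nor condition (1).

\begin{thmA}\label{rigid}
Consider finitely presented pairs, given with solutions to the word problem in their
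peripheral subgroups.
\begin{enumerate}
\item There is an algorithm that lists, up to conjugation, the isomorphisms between two
rigid pairs. In particular it computes the finite group $\Out(G,\cP)$ of a rigid pair.
\item If one can decide whether a finite subset of a peripheral subgroup generates it,
then one can decide whether a pair is rigid.
\end{enumerate}
\end{thmA}

Part (1) removes residual finiteness from the solution in \cite{DG18}. Part (2) allows
torsion, and so answers \cite[Question 1.9]{DT}. We also solve the mixed Whitehead
problem for virtually polycyclic groups, which is one half of \cite[Question 1.8]{DT}.
The other half, about congruences, is bypassed and not answered. We do not know whether,
in the presence of torsion, computable orders can be weakened to the word problem in
Theorem \ref{main}.

\section{Strategy}

Isomorphism of finitely presented marked pairs can be verified by enumeration, so we
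must find a way to certify non-isomorphism. The outline is that of
\cite{Sel,DGr,DG11,DT}: split over finite groups, split the pieces canonically over
elementary subgroups, and compare the vertex groups.

The difference lies in the treatment of rigid groups. Bestvina and Paulin
\cite{Be,Pau} showed that isomorphisms which move every point of a hyperbolic space
further and further converge to an action on an $\R$-tree. We observe that such actions
are the solutions of a recursively enumerable system of piecewise linear inequalities.
By compactness, as in \cite{CM,Pau}, if there is no solution then some finite subsystem
has none, even when a small error is allowed. Linear programming finds this subsystem.
It certifies rigidity, and the size of the error bounds the word length of
isomorphisms. This step, in Section \ref{s:list}, uses neither equations in groups nor
Dehn fillings.

Having a certificate of rigidity, we can search for a splitting whose non-elementary
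vertex groups are rigid (Section \ref{s:split}). It need not be canonical, since it may
cut surfaces into pieces. We do not identify these surfaces. Instead we merge them into
hyperbolic vertex groups (Section \ref{s:canon}), to which \cite{DG11} applies. The
comparison of graphs of groups in Section \ref{s:main} proves (1)$\Rightarrow$(3) in
Theorem \ref{main}. Section \ref{s:poly} deduces Theorem \ref{poly}, and Section
\ref{s:conv} proves (2)$\Rightarrow$(1). The implication (3)$\Rightarrow$(2) is trivial.

\section{Relatively hyperbolic groups}

\subsection{Definitions}

Let $(G,\cP)$ be a pair. A subgroup is \emph{parabolic} if it lies in a member of $\cP$,
and \emph{elementary} if it is parabolic or virtually cyclic (possibly finite). It is
\emph{loxodromic} if it is elementary, infinite and not parabolic, and an element is
loxodromic if it generates such a subgroup. We use these standard facts
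\cite{Bo12,Os,Os2,DG18}.

\begin{itemize}
\item[(R1)] Members of $\cP$ are self-normalizing, and distinct members have finite
intersection. An infinite elementary subgroup lies in a unique maximal one.
\item[(R2)] An infinite non-parabolic subgroup contains a loxodromic element. A
non-elementary subgroup contains a free group of rank two whose nontrivial elements are
loxodromic.
\item[(R3)] We still have a pair after removing conjugacy classes of virtually cyclic
groups from $\cP$, or adding finitely many classes of maximal loxodromic subgroups.
\item[(R4)] Suppose that $G$ acts cocompactly on a tree with finitely generated
elementary edge stabilizers, and that the members of $\cP$ are elliptic. Then a vertex
stabilizer $V$ forms a pair with the infinite groups $V\cap P$, $P\in\cP$
(\cite[\S3]{GL15} and \cite[Theorem 9.1]{Hr}).
\end{itemize}

Fix finite symmetric generating sets $S_i$ of $P_i$, and $S\supset\bigcup S_i$ of $G$.
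The \emph{cusped graph} $X$ of \cite{GM} is the Cayley graph of $G$ with a horoball
attached to each coset $gP_i$. The horoball has vertices $(x,t)$ with $x\in gP_i$ and
\emph{depth} $t\in\mathbb N$, where $(x,0)=x$. Edges join $(x,t)$ to $(x,t+1)$, and to
$(xp,t)$ when $0<|p|_{S_i}\le 2^t$. The graph $X$ is locally finite and hyperbolic, and
$G$ acts freely on its vertices. An element is loxodromic exactly when its stable
translation length $\tau$ on $X$ is positive.

We use the four-point definition of $\delta$-hyperbolicity:
\[ d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\,d(x,w)+d(y,z)\}+2\delta. \]
There is a universal integer $\kappa\ge1$ such that the following hold in every geodesic
$\delta$-hyperbolic space, for isometries $a,b$ that move two points $x,y$ by at most $r$
(see \cite{CDP,BH,Pau}).

\begin{itemize}
\item[(H1)] The isometry $a$ moves each point of $[x,y]$ by at most $\kappa(r+\delta)$.
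\item[(H2)] If $d(x,y)>\kappa(r+\delta)$, then $[a,b]$ moves each point in the middle
third of $[x,y]$ by at most $\kappa\delta$. (There, $a$ and $b$ act as translations up to
an error $O(\delta)$.)
\item[(H3)] $d(x,a^2x)\le d(x,ax)+\tau(a)+2\delta$.
\item[(H4)] A finite group of isometries has an orbit of diameter at most $\kappa\delta$.
\end{itemize}

\subsection{Algorithmic tools}

A pair is \emph{effective} if it is given by a finite presentation relative to the $P_i$,
together with solutions to the word problem in the $P_i$. The $P_i$ need not be finitely
presented. A property is \emph{semi-decidable} if some procedure halts exactly when it
holds. The next lemma is a variant of results of \cite{Da08,DG13}.

\begin{lem}\label{delta}
Suppose given a finite presentation of a group $G$ relative to finitely generated
subgroups $P_i$, and solutions to the word problem in the $P_i$. It is semi-decidable
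whether $G$ is hyperbolic relative to the $P_i$. If it is, one can solve the word problem
in $G$ and compute an integer $\delta\ge1$ such that $X$ is $\delta$-hyperbolic.
\end{lem}

\begin{proof}
Build a $2$-complex $Y$ with a base vertex, a loop for each generator, a $2$-cell for each
relator, and a cusp for each $i$. The cusp is a ray issuing from the base vertex, with a
loop at its $t$-th vertex for each $p\in P_i$ with $0<|p|_{S_i}\le2^t$ (the loops of $S_i$
when $t=0$), and a $2$-cell along each closed path of length at most $5$ whose label is
trivial in $P_i$. The complex $Y$ is locally finite and computable. Up to repeated cells,
its universal cover $\widetilde Y$ is the cusped $2$-complex of \cite{GM}. By
\cite[Proposition 3.7 and Theorem 3.25]{GM}, the horoballs satisfy a linear isoperimetric
inequality with a universal constant, and $\widetilde Y$ satisfies a linear isoperimetric
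inequality if and only if $G$ is relatively hyperbolic. Subdivide so that $Y$ is
simplicial, and let $c$ be the resulting universal constant for horoballs.

Papasoglu's theorem \cite{Pap} (see \cite[Appendix A]{Ol}) concerns loops of length $L$
and area $A$ in a simply connected simplicial $2$-complex, and an integer $K>0$. It says
that if all loops with $K^2/2\le A\le240K^2$ satisfy $L^2\ge2\cdot10^4A$, then all loops
with $A\ge K^2$ satisfy $A\le KL$.

For $K\ge200c$ the hypothesis is decidable. Indeed it holds for loops with $L\ge2200K$ and
for loops inside a horoball. The other loops project to a computable finite set of loops
of $Y$, and we can list their fillings of area at most $240K^2$. If $\widetilde Y$
satisfies a linear isoperimetric inequality, the hypothesis holds for large $K$. So we
search for such a $K$. It yields an isoperimetric constant, hence $\delta$
\cite[III.H.2.9]{BH} and a solution to the word problem.
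\end{proof}

In particular, balls in the cusped graph of an effective pair are computable.

\begin{lem}\label{semi}
In an effective pair, each of the following properties of a finitely generated subgroup
$H$ is semi-decidable: it is finite; it is parabolic; it is virtually cyclic; it contains
a loxodromic element; it is non-elementary. Given infinite virtually cyclic subgroups, one
can compute presentations for them and list the isomorphisms between them up to
conjugation.
\end{lem}

\begin{proof}
The first two properties are verified by enumeration. By (H3), an element $g$ is
loxodromic if and only if $d(1,g^{2m})>d(1,g^m)+2\delta$ for some $m$. By (R2), $H$ is
non-elementary if and only if $[a^2,b^2]$ is loxodromic for some $a,b\in H$.

An infinite virtually cyclic group is an extension of $\mathbb Z$ or $D_\infty$ by a finite
group $F$. Search for such an extension together with a surjection onto $H$ that is
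injective on $F$. If $H$ is infinite, this surjection is an isomorphism. Since
$\Out(\mathbb Z)$ and $\Out(D_\infty)$ have order two and $F$ is finite, there are only
finitely many maps to test when listing isomorphisms.
\end{proof}

\begin{lem}\label{conj}
Let $(G,\cP)$ be an effective pair, and suppose that conjugacy of tuples is decidable in
each $P_i$. Then it is decidable in $G$. Moreover, given a tuple $h$, one can compute a
finite list that represents every $P_i$-conjugacy class of tuples of $P_i$ conjugate to $h$
in $G$.
\end{lem}

\begin{proof}
First, if $p\in P_i$ and $d(1,p)\le R$ with $R\ge1$, then $|p|_{S_i}$ is bounded computably
in terms of $R$. Indeed $p$ moves deep points of the vertical ray above $1$ by at most $1$,
so by (H1) it moves the whole ray by at most $R_1=\kappa(R+\delta)$. A geodesic from
$(1,R_1+1)$ to $(p,R_1+1)$ then stays in the horoball, so $|p|_{S_i}\le R_12^{2R_1+1}$.

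Let the entries of $h$ and $h'$ have length at most $r\ge1$, and put $R=\kappa(r+\delta)$.
Let $B$ be the finite set of tuples of the same size whose entries move $1$ by at most $R$.
By the first paragraph, we can find those which lie in $P_i$. If $g^{-1}hg=h'$, then (H1)
shows that $x^{-1}hx\in B$ for every vertex $x$ of depth $0$ on a geodesic $[1,g]$. Let
$x,x'$ be consecutive such vertices. If the geodesic reaches depth greater than $R$ between
them, then $h$ preserves that horoball, so $x^{-1}hx$ and $x'^{-1}hx'$ lie in some $P_i$ and
are conjugate there. Otherwise $\ell=d(x,x')$ satisfies $\ell\le2\log_2(\ell2^R)+3$ and is
bounded. Thus $h$ and $h'$ are conjugate if and only if they are joined by a chain in $B$,
each step of which is a conjugation of bounded length or a conjugation inside some $P_i$.
This is decidable.

If $g^{-1}hg$ lies in $P_i$, join $1$ by a geodesic to a very deep vertex above $gP_i$. Its
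last vertex $x$ of depth $0$ lies in $gP_i$, and $x^{-1}hx\in B$ by (H1). So the members of
$B$ that lie in $P_i$ and are conjugate to $h$ form the required list.
\end{proof}

\subsection{Splittings of groups}

Groups act on trees without inversion. For a marked pair $(G,\cP,\h)$, a $G$-tree is
\emph{relative} if the members of $\cP$ and the \emph{marked subgroups}
$\langle h_j\rangle$ are elliptic. The marked pair is \emph{one-ended} if $G$ fixes a point
in every relative tree with finite edge stabilizers; for us this includes finite groups. It
is \emph{rigid} if $G$ is non-elementary and fixes a point in every relative tree with
elementary edge stabilizers.

\begin{thm}[{Guirardel--Levitt \cite[Corollary 9.10]{GL15}}]\label{rips}
Let $(G,\cP,\h)$ be rigid. Suppose that $G$ acts on an $\R$-tree with elementary arc
stabilizers, and that each peripheral or marked subgroup fixes a point. Then $G$ fixes a
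point.
\end{thm}

\begin{lem}\label{enum}
Given a finite presentation of $G$, one can enumerate its decompositions as a finite graph
of groups with finitely generated edge groups. Each comes with generators for the edge
groups, and with a finite presentation of each vertex group relative to the incident edge
groups.
\end{lem}

\begin{proof}
Take a finite connected graph, a finite presentation at each vertex, and, for each edge, two
tuples of words of the same size, one at each end. The usual recipe turns this into a finite
presentation. We enumerate such data together with an isomorphism to $G$. Replace each
vertex group and edge group by its image in $G$. This only adds relations that hold in $G$,
so it gives a genuine graph of groups with fundamental group $G$. Since $G$ is finitely
presented, every decomposition in the statement arises in this way.

Now replace only the edge groups by their images, and add their relations to the vertex
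presentations. The edge groups embed in the resulting vertex groups, because they embed in
$G$. So this too is a graph of groups with fundamental group $G$. Its vertex groups
therefore embed in $G$, which gives the relative presentations.
\end{proof}

We write $i_e\colon G_e\to G_v$ for the attaching map at the origin $v$ of an oriented edge
$e$. The next lemma is standard \cite{Bass}.

\begin{lem}\label{bass}
Let $G$ and $G'$ be fundamental groups of graphs of groups. An isomorphism
$\Phi\colon G\to G'$, with a $\Phi$-equivariant isomorphism of Bass--Serre trees, induces a
graph isomorphism $\mu$ and isomorphisms $\phi_v\colon G_v\to G'_{\mu v}$ and
$\phi_e\colon G_e\to G'_{\mu e}$ such that $\phi_vi_e$ and $i_{\mu e}\phi_e$ are conjugate
in $G'_{\mu v}$. Conversely, all such data are induced by some $\Phi$. In both cases
$\Phi|_{G_v}$ and $\phi_v$ are conjugate in $G'$.
\end{lem}

We also use the marked isomorphism theorem for hyperbolic groups.

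\begin{thm}[{Dahmani--Guirardel \cite[Theorem 4]{DG11}}]\label{hyp}
The marked isomorphism problem is solvable for hyperbolic groups.
\end{thm}

\section{An algorithm that lists isomorphisms}\label{s:list}

In this section all pairs are effective.

\subsection{A system of inequalities}

For $N\ge1$, call $(a,b)\in G^2$ an \emph{$N$-test} if the commutators $[a^i,b]$,
$1\le i\le N+1$, are distinct and generate a non-elementary subgroup. The $N$-tests can be
enumerated, by Lemma \ref{semi}. Every non-elementary subgroup contains one, by (R2).

\begin{lem}\label{test}
One can compute $N$ such that any set of more than $N$ elements moving some point of $X$ by
at most $\kappa\delta$ generates a parabolic subgroup. For this $N$, every $N$-test $(a,b)$
and all $x,y\in X$ satisfy
\begin{equation}\label{star}
d(x,y)\le\kappa\Big((N+1)\max\{d(x,ax),d(x,bx),d(y,ay),d(y,by)\}+\delta\Big).
\end{equation}
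In a $G$-tree with elementary edge stabilizers, \eqref{star} holds with $\delta=0$ for every
$N$ and every $N$-test.
\end{lem}

\begin{proof}
Let $N$ bound the number of vertices in balls of radius $\kappa\delta+1$ centered at vertices
of depth at most $\kappa\delta+1$. Elements that move a deeper vertex by at most
$\kappa\delta+1$ preserve its horoball. This proves the first assertion. If \eqref{star}
fails, then by (H2) all the $[a^i,b]$ move the middle third of $[x,y]$ by at most
$\kappa\delta$. In $X$ they then generate a parabolic subgroup, and in a tree they fix an
edge. Both conclusions contradict the definition of an $N$-test.
\end{proof}

Let $(G,\cP,\h)$ be a marked pair and let $N\ge1$. Let $\cE$ be the finite set of products of
one or two elements taken from the same $S_i$ or from the same $h_j$. Let $\Omega$ be the
countable set of formal terms built from a symbol $o$ by the operations $y\mapsto sy$, for
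$s\in S$, and $(y,z)\mapsto m(y,z)$. Words in $S$ act on $\Omega$, and we regard elements of
$\cE$ and entries of $N$-tests as words. Consider the following conditions on real unknowns
$d(y,z)$, $y,z\in\Omega$, with a parameter $\eta\ge0$.

\begin{itemize}
\item[(a)] $d$ is a pseudo-metric, and $d(y,m(y,z))=d(m(y,z),z)=d(y,z)/2$.
\item[(b)] $d(sy,sz)=d(y,z)$ for $s\in S$, and $d(y,wy)=0$ for each word $w$ trivial in $G$.
\item[(c)] The four-point inequality holds with $\eta$ in place of $\delta$.
\item[(d)] $\max_{s}d(o,so)\le2$, and $\max_sd(y,sy)\ge1$ for each $y$.
\item[(e)] $d(o,g^2o)\le d(o,go)+3\eta$ for each $g\in\cE$.
\item[(f)] Inequality \eqref{star} holds for each $N$-test, with $\eta$ in place of $\delta$.
\end{itemize}

This is a recursively enumerable list of closed conditions, which become weaker as $\eta$
grows. Let $\Sigma_n$ consist of the first $n$ conditions, with $\eta=1/n$. It is a finite
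Boolean combination of linear inequalities with rational coefficients, so we can decide
whether it has a real solution.

\begin{lem}\label{model}
Let $G$ act on a geodesic $\delta$-hyperbolic space so that \eqref{star} holds for all
$N$-tests. Suppose that $\Delta\ge\delta$, and that $\Delta\ge\tau(g)$ for all $g\in\cE$. Put
$\lambda=\inf_x\max_sd(x,sx)$. If $\lambda>0$ and $\lambda\ge n\Delta$, then $\Sigma_n$ has a
solution.
\end{lem}

\begin{proof}
Interpret $o$ as a point moved at most $2\lambda$ by $S$, interpret each $m(y,z)$ as a
midpoint, and divide the metric by $\lambda$. Condition (e) follows from (H3), and the others
are immediate.
\end{proof}

\begin{thm}\label{cert}
For any $N\ge1$, a non-elementary marked pair is rigid if and only if some $\Sigma_n$ has no
solution. In particular, rigidity is semi-decidable.
\end{thm}

\begin{proof}
If it is not rigid, it acts without a fixed point on a relative tree with elementary edge
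stabilizers. There $\lambda>0$, so Lemmas \ref{test} and \ref{model}, with $\Delta=0$, solve
every $\Sigma_n$.

Conversely, suppose that each $\Sigma_n$ has a solution $d_n$. For given $y,z$, induction on
terms shows that finitely many conditions from (a), (b) and (d) bound $d(y,z)$. Hence a
subsequence of $(d_n)$ converges pointwise, and the limit satisfies all the conditions with
$\eta=0$. Let $Z$ be the completion of the associated metric space. It is connected by (a)
and $0$-hyperbolic by (c), so it is an $\R$-tree. By (b), $G$ acts on $Z$ by isometries.

The second inequality of (d) and the inequalities (f) extend to $Z$ by continuity. So $G$
fixes no point, and no $N$-test fixes two distinct points. Arc stabilizers are therefore
elementary. A hyperbolic isometry $g$ of an $\R$-tree satisfies $d(o,g^2o)>d(o,go)$, so the
elements of $\cE$ are elliptic by (e). By Serre's lemma, each peripheral or marked subgroup
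fixes a point. By Theorem \ref{rips}, the marked pair is not rigid.
\end{proof}

\subsection{Bounding isomorphisms}

A \emph{candidate} for two pairs consists of maps $\phi\colon S\to G'$ and
$\psi\colon S'\to G$. It is \emph{genuine} if these extend to mutually inverse isomorphisms of
pairs.

\begin{prop}\label{list}
Let $(G,\cP,\h)$ and $(G',\cP',\h')$ be marked pairs, the first of them rigid.
\begin{enumerate}
\item One can compute $D$ such that every isomorphism of marked pairs is conjugate to one,
$\phi$, with $|\phi(s)|_{S'}\le D$ for all $s\in S$.
\item If both are rigid, one can compute a finite list of candidates that contains, up to
conjugation, every isomorphism of marked pairs together with its inverse.
\item It is semi-decidable whether a candidate fails to be genuine.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Compute $\delta$ and $N$ for the cusped graph $X'$ of $G'$. An isomorphism $\phi$ sends
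$N$-tests to $N$-tests, so the resulting action of $G$ on $X'$ satisfies \eqref{star}. For
$g\in\cE$, the element $\phi(g)$ is parabolic or conjugate to a product of at most two entries
of $\h'$. Thus we can compute an integer $\Delta$ as in Lemma \ref{model}, independent of
$\phi$. By Theorem \ref{cert} we can find $n$ such that $\Sigma_n$ has no solution. Then
$\lambda<n\Delta$, so some vertex is moved at most $D_0=n\Delta+1$ by $\phi(S)$. Its depth is
at most $D_0$, since $G'$ preserves no horoball. So a vertex of depth $0$ is moved at most
$3D_0$, and after conjugating $\phi$ this vertex is $1$. The ball of radius $3D_0$ is finite
and computable, which gives $D$.

(2) Take $\phi$ as in (1), and let $D'$ be the bound in the opposite direction. For some
$g\in G$, the map $\theta=\ad_g\circ\phi^{-1}$ sends $S'$ to elements of length at most $D'$.
Then $gsg^{-1}=\theta\phi(s)$ has length at most $DD'$ for $s\in S$. So $S$ moves both $1$ and
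$g^{-1}$ by a bounded amount. Applying \eqref{star} in $X$ to one fixed test bounds $d(1,g)$.
This bounds the length of $\phi^{-1}(s')=g^{-1}\theta(s')g$ for $s'\in S'$.

(3) By (R1) and (R2), a candidate is not genuine exactly when one of its maps violates a
relation, or one of the composites moves a generator, or the image of a peripheral subgroup
contains a loxodromic element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
(1) For finitely presented pairs, being genuine is also semi-decidable, hence decidable. If two
isomorphisms differ by a conjugation, \eqref{star} bounds the conjugator. So we can extract one
representative of each conjugacy class from the list.

(2) By Lemma \ref{semi} and Theorem \ref{cert}, it remains to certify that a non-elementary
pair is not rigid. Such a pair has a nontrivial relative one-edge splitting over an elementary
subgroup $E$. As $G$ is finitely presented, we may take $E$ finitely generated
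\cite[\S2]{GL17}. We enumerate these splittings by Lemmas \ref{semi} and \ref{enum}. An HNN
extension is nontrivial. For an amalgam we must verify that $E\ne A$ for both factors $A$. This
holds if $A$ is non-elementary, and can be checked if $A$ is virtually cyclic. If $A$ is
infinite, parabolic and different from $E$, then it fixes only one vertex. The peripheral
subgroup containing $A$ must fix that vertex, so it equals $A$, and our hypothesis lets us
verify that $E\neq A$.
\end{proof}

\section{Splittings}\label{s:split}

Throughout this section, $(G,\cP,\h)$ is a non-elementary marked pair.

\begin{defn}
A \emph{maximal tree} is a cocompact relative $G$-tree $T$, with an invariant bipartition into
\emph{black} and \emph{white} vertices, that satisfies the following.
\begin{itemize}
\item[(M1)] The map $w\mapsto G_w$ is a bijection from the white vertices to a family
$\cP^+\supset\cP$ such that $(G,\cP^+)$ is a pair. The members of $\cP^+\setminus\cP$ are
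loxodromic, and their vertices have valence at least $2$.
\item[(M2)] Edge stabilizers are infinite and finitely generated.
\item[(M3)] For each black vertex $v$, the marked pair $(G_v,\Inc_v,\h_v)$ is rigid.
\end{itemize}
Here $\Inc_v$ is the set of stabilizers of edges at $v$. The marking $\h_v$ has one conjugate of
$h_j$ in $G_v$ for each $j$ such that $\langle h_j\rangle$ is infinite, fixes a vertex in the
orbit of $v$, and fixes no edge.
\end{defn}

We call a white vertex \emph{peripheral} or \emph{loxodromic} according to its stabilizer. By
(M1) and (R1), an infinite subgroup fixes at most one white vertex. Hence:
\begin{itemize}
\item[$(\dagger)$] all the edges fixed by an infinite subgroup contain the same white vertex.
\end{itemize}
It follows that $\Inc_v$ consists of the infinite intersections of $G_v$ with members of $\cP^+$.
So $(G_v,\Inc_v)$ is indeed a pair, by (R4). Its elementary subgroups are the subgroups of $G_v$
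that are elementary in $G$.

\subsection{Crossing a maximal tree}

Suppose that $V$ has a finite normal subgroup $F$ such that $V/F$ is the fundamental group of a
compact hyperbolic $2$-orbifold. The \emph{boundary subgroups} of $V$ are the conjugates of the
full preimages of the groups of boundary components. They are maximal virtually cyclic. We call a
marked pair $(V,\cQ,\h)$ \emph{Fuchsian} if $V$ has such a description, with nonempty boundary, in
which each member of $\cQ$ is a boundary subgroup and each marked subgroup lies in one.

The next proof adapts the core arguments of \cite{FP,Gu}. Its first step follows \cite{Wi,To}.

\begin{prop}\label{cross}
Let $T$ be a maximal tree, and let $U$ be a relative $G$-tree with elementary edge stabilizers. Let
$v$ be a black vertex of $T$ such that $V=G_v$ is not elliptic in $U$, and let $U_v$ be the minimal
$V$-invariant subtree. Then:
\begin{enumerate}
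\item for each edge $e$ of $U_v$, the group $G_e$ is not elliptic in $T$;
\item the stabilizer in $V$ of each vertex of $U$ is virtually cyclic;
\item $(V,\Inc_v,\h_v)$ is Fuchsian.
\end{enumerate}
\end{prop}

\begin{proof}
If $\eps$ is an edge of $T$ and $G_\eps$ is not elliptic in $U$, then $G_\eps$ is loxodromic. It
acts properly and cocompactly on a unique line $L_\eps\subset U$. The \emph{lines at $v$} are the
$L_\eps$ with $v\in\eps$, counted once for each $\eps$. They lie in $U_v$.

When the edges of a tree are partitioned into subtrees, the \emph{skeleton} is the bipartite tree
that joins each of these subtrees to each of its vertices.

\emph{Step 1: each edge $e$ of $U_v$ lies on at least two lines at $v$.} Collapse all edges of $U_v$
outside the orbit $Ve$. This gives a $V$-tree $\bar U$ with no fixed point and with elementary edge
stabilizers, in which the marked subgroups are elliptic. If $e$ lies on no line at $v$, the members
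of $\Inc_v$ are also elliptic in $\bar U$, contradicting (M3). If $e$ lies on exactly one, then the
images of the lines meeting $Ve$ in an edge partition the edges of $\bar U$. The stabilizer in $V$ of
such an image is the corresponding $G_\eps$. So the skeleton is a relative $V$-tree with elementary
edge stabilizers and no fixed point, again contradicting (M3).

\emph{Step 2: proof of (1).} For an edge $e$ of $U_v$, let $T_e\subset T$ be the union of the edges
$\eps$ with $e\subset L_\eps$. By Step 1 it is nonempty. Step 1 applies to each of its black vertices,
so these have valence at least $2$ in $T_e$. The same holds at white vertices, by (M1), since all
edges at a loxodromic vertex have the same line. Thus every edge of $T_e$ lies on a line in $T_e$.

The group $G$ has finitely many orbits on the pairs $(\eps,e')$ with $e'$ an edge of $L_\eps$. Hence
$G_e$ acts cocompactly on $T_e$. As $T_e$ is unbounded, $G_e$ is not elliptic in $T$, which is (1).
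So $G_e$ is loxodromic, and $T_e$ stays at bounded distance from its axis in $T$. Therefore $T_e$ is
that axis. We conclude that $e$ lies on exactly two lines at $v$. The group $V\cap G_e$ permutes them,
so it is finite.

\emph{Step 3: proof of (2).} For a vertex $x$ of $U_v$, define a graph $\mathrm{Lk}(x)$. Its vertices
are the edges of $U_v$ at $x$, and each line at $v$ through $x$ gives an edge joining the two that it
uses. By Step 2, each component of $\mathrm{Lk}(x)$ is a circle or a line, and its stabilizer in $V$ is
virtually cyclic.

Consider the equivalence relation on edges of $U_v$ generated by lying on a common line at $v$. The
classes are subtrees. The edges of one class at $x$ form one component of $\mathrm{Lk}(x)$, as one sees
by projecting a chain of equivalent edges to the directions at $x$. So the skeleton is a relative
$V$-tree with virtually cyclic edge stabilizers. By (M3), $V$ preserves a class, which is all of $U_v$
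by minimality. Thus every $\mathrm{Lk}(x)$ is connected, and the stabilizer $V_x$ is virtually cyclic.
Projection to $U_v$ gives (2) for all vertices of $U$.

\emph{Step 4: proof of (3).} Glue a strip $L_\eps\times[0,1]$ to $U_v$ along $L_\eps\times\{0\}$ for each
line at $v$. Then remove a small open neighborhood of each vertex whose link is a line. By Steps 2 and 3,
the result is a simply connected surface with boundary, on which $V$ acts properly and cocompactly. The
kernel is finite, and the quotient orbifold is hyperbolic since $V$ is not virtually cyclic. The boundary
subgroups are the non-elliptic members of $\Inc_v$ and the infinite groups $V_x$. An elliptic member of
$\Inc_v$ has finite index in some $V_x$, so equals it by (R1). Each marked subgroup of $\h_v$ is infinite
and elliptic, so lies in an infinite $V_x$.
\end{proof}

\subsection{Finding a maximal tree}

\begin{prop}\label{exist}
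A maximal tree exists if and only if $(G,\cP,\h)$ is one-ended.
\end{prop}

\begin{proof}
Let $T$ be a maximal tree, and let $U$ be a relative tree with finite edge stabilizers. By Proposition
\ref{cross}(1), black stabilizers are elliptic in $U$. So are white ones, since each is peripheral or
contains an edge stabilizer with finite index. Each of these infinite groups fixes a unique vertex of $U$.
By (M2) this vertex is the same for adjacent vertices of $T$, so $G$ fixes it.

Conversely, assume one-endedness. We start from the canonical JSJ tree over elementary subgroups, relative
to the peripheral and marked subgroups (\cite[\S3]{GL15}, \cite[\S9]{GL17}). It is minimal and bipartite,
and its edge stabilizers are infinite and finitely generated. White vertices have pairwise distinct maximal
elementary stabilizers. A black stabilizer is non-elementary, and is of one of two kinds. Either it is
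elliptic in every relative tree with elementary edge stabilizers, or it is quadratically hanging with finite
fiber. The latter means that it is a finite extension of a hyperbolic $2$-orbifold group as above, and that
its incident edge stabilizers, and its intersections with conjugates of peripheral or marked subgroups, are
finite or lie in boundary subgroups. By one-endedness, each boundary subgroup contains an infinite group
from this list \cite[Lemma 5.16]{GL17}.

Refine the tree at each vertex of the second kind, by cutting the orbifold along a maximal family of disjoint
essential simple closed geodesics. Lifts of the geodesics give white vertices of valence $2$, whose
stabilizers are maximal loxodromic. Complementary regions give black vertices. Next, a group $P\in\cP$ which
is not a white stabilizer fixes a unique vertex, which is black. Attach there a white leaf with stabilizer
$P$. Now (M2) holds, and (M1) holds by (R3).

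At a black vertex of the first kind, a splitting violating (M3) would refine the tree to a relative tree in
which $G_v$ is not elliptic. At a new black vertex, all boundary subgroups are elliptic in any splitting
relative to $\Inc_v$ and $\h_v$. A nontrivial such splitting over elementary subgroups would be dual to
essential simple closed geodesics \cite[Proposition 5.4]{GL17}, and there are none left. So (M3) holds.
\end{proof}

\begin{prop}\label{find}
Suppose that the peripheral subgroups lie in a class with computable orders. There is a procedure that halts
if and only if $(G,\cP,\h)$ is one-ended, and then outputs the graph of groups of a maximal tree. It also
\emph{places} a conjugate of each $h_j$ in a vertex group, in such a way that $\langle h_j\rangle$ is finite,
or is placed at a white vertex, or contributes to $\h_v$.
\end{prop}

\begin{proof}
Enumerate bipartite decompositions by Lemma \ref{enum}, with conjugates of the $h_j$ in vertex groups. We check
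that the required conditions are semi-decidable. For (M1), verify that the white vertex groups are conjugates
of $P_1,\dots,P_n$, one of each, together with loxodromic subgroups. Verify by Lemma \ref{delta} that $G$ is
hyperbolic relative to this list. A loxodromic vertex has valence at least $2$ if it meets two edges of the
quotient graph, or one edge with a proper edge group. This can be checked in a virtually cyclic group.

Orders of subgroups of white vertex groups are computable, which settles (M2). An infinite marked subgroup
either fixes a white vertex, or contains an element loxodromic for $\cP^+$ and fixes no edge. So a placement
as in the statement exists and can be verified, and it identifies the $\h_v$. The pairs $(G_v,\Inc_v)$ are
effective by Lemma \ref{enum}, so (M3) is semi-decidable by Theorem \ref{cert}.
\end{proof}

\section{Finding a canonical splitting}\label{s:canon}

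Let $T$ be a maximal tree and $\Theta$ an invariant set of black vertices. Collapse every edge that joins a
loxodromic vertex to a black vertex outside $\Theta$, and call the result $T_\Theta$. Its vertices have three
\emph{types}: peripheral vertices, vertices of $\Theta$, and the others, which we call \emph{clusters}. No edge
joins two vertices of the same type. Property $(\dagger)$ has two consequences.

\begin{itemize}
\item[(i)] An infinite non-parabolic subgroup fixes at most one cluster. Indeed, if it fixes an edge of
$T_\Theta$, then its fixed vertices are the cluster of one loxodromic vertex and some neighbors of that cluster
in $\Theta$.
\item[(ii)] A peripheral vertex is adjacent to another vertex exactly when their stabilizers have infinite
intersection. A cluster is adjacent to a vertex of $\Theta$ exactly when the intersection is infinite and not
parabolic.
\end{itemize}

\begin{prop}\label{unique}
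Let $T$ and $T'$ be maximal trees for the same marked pair.
\begin{enumerate}
\item A black stabilizer of $T$ that is elliptic in $T'$ is a black stabilizer of $T'$.
\item Let $\Theta$ and $\Theta'$ be invariant sets of black vertices of $T$ and $T'$ with the same set of
stabilizers. Then there is an equivariant, type-preserving isomorphism $T_\Theta\to T'_{\Theta'}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The group $V$ in question is non-elementary, so it lies in a black stabilizer $V'$ of $T'$. By Proposition
\ref{cross}(2), with the trees exchanged, $V'$ is elliptic in $T$. As $V$ fixes only one vertex of $T$, we get
$V'=V$.

(2) A vertex of $T_\Theta$ is determined by its type and its stabilizer. By (ii), it suffices to show that the
cluster stabilizers are the same in both trees. We claim that if a vertex $v$ of $T$ belongs to a cluster, then
$G_v$ fixes a cluster of $T'_{\Theta'}$.

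Suppose that $v$ is black. If $G_v$ is elliptic in $T'$, then by (1) it stabilizes a black vertex outside
$\Theta'$. Otherwise, by Proposition \ref{cross}(1), no edge stabilizer of its minimal subtree in $T'$ is elliptic
in $T$. So this subtree contains no peripheral vertex and no vertex of $\Theta'$, and it lies in one cluster.

Suppose that $v$ is loxodromic, with distinct neighbors $u_1,u_2$. Choose a normal subgroup $A$ of finite index in
$G_v$ that fixes both. If some $u_i\notin\Theta$, then $A$ fixes a cluster of $T'_{\Theta'}$ by the previous case.
If both lie in $\Theta$, then $A$ fixes two vertices of $T'$, hence a loxodromic vertex, hence a cluster. This
cluster is unique by (i), so $G_v$ fixes it. The claim is proved.

Adjacent vertices in a cluster share a loxodromic edge stabilizer, so by (i) they give the same cluster of
$T'_{\Theta'}$. We obtain an equivariant map from clusters of $T_\Theta$ to clusters of $T'_{\Theta'}$, and
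symmetrically a map back. By (i) both composites are the identity, so the stabilizers agree.
\end{proof}

We want to choose $\Theta$ so that the clusters are hyperbolic groups. We may be unable to decide whether an edge
group is virtually cyclic, but the following weaker statement is enough.

\begin{lem}\label{label}
There is an algorithm that, given a rigid effective marked pair $(V,\cQ,\h)$ whose marked subgroups are infinite,
outputs a true statement among the following two:
\begin{itemize}
\item[(A)] all members of $\cQ$ are virtually cyclic;
\item[(B)] $(V,\cQ,\h)$ is not Fuchsian.
\end{itemize}
\end{lem}

\begin{proof}
Statement (A) is semi-decidable. We run in parallel a procedure that halts only if (B) holds, and does halt if (A)
fails.

If some marked subgroup is non-elementary, then (B) holds, and we discover this by Lemma \ref{semi}. Otherwise,
let $\cQ^+$ be obtained from $\cQ$ by adding the conjugates of the maximal elementary subgroups containing the
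marked subgroups. We find it by a search, using (R3) and Lemma \ref{delta}. The unmarked pair $(V,\cQ^+)$ is rigid,
and it is Fuchsian if $(V,\cQ,\h)$ is.

Suppose that it is Fuchsian, with finite normal subgroup $F$ and orbifold $O$. We bound the complexity of these data.
By (H4) and normality, $F$ moves all points of some $V$-orbit in the cusped graph by at most $\kappa\delta$. Since
$V$ preserves no horoball, (H1) shows that $F$ moves a vertex of depth $0$ by a computably bounded amount. This
bounds $|F|$. A finite subgroup of $V$ has order at most $N$ or is parabolic, by (H4) and Lemma \ref{test}. In the
second case it lies in a boundary subgroup, so has order at most $2|F|$. Finally, if $V$ has $r$ generators, then
$-\chi(O)\le r-1$, by Schreier's formula applied to a free subgroup of finite index in $V/F$.

Only finitely many orbifolds have bounded $-\chi$ and bounded isotropy groups, and we can list them. For each we can
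list presentations of all extensions of its group by a finite group of bounded order, by choosing an action of the
generators and values of the relators. Equip each of these virtually free groups with each union of conjugacy classes
of boundary subgroups. We get a finite list of effective pairs, the \emph{models}, which contains $(V,\cQ^+)$ up to
isomorphism if the latter is Fuchsian.

Proposition \ref{list}(1) gives finitely many maps from the generators of $V$ to the models, which represent all
isomorphisms of pairs up to conjugation. For each map, search for a violated relation, a nontrivial element with
trivial image, or a peripheral element with loxodromic image. If all the searches succeed, then (B) holds. If (A)
fails, they do all succeed, by (R2), because parabolic subgroups of the models are virtually cyclic.
\end{proof}

\section{Proof of the main result}\label{s:main}

We prove (1)$\Rightarrow$(3) in Theorem \ref{main}. Assume (1), and let $(G,\cP,\h)$ and $(G',\cP',\h')$ be marked
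pairs with peripheral subgroups in $\cC$. Two tuples $a,b$ in a group $P\in\cC$ with generating tuple $S$ are
conjugate if and only if the markings $(S,a)$ and $(S,b)$ of $P$ are isomorphic. So Lemma \ref{conj} applies to all
pairs with peripheral subgroups in $\cC$.

If $\cP$ or $\cP'$ is empty, Theorem \ref{hyp} gives the answer. If both are nonempty and one of the groups is
elementary, then that group is itself peripheral, and (1) gives the answer. Lemma \ref{semi} recognizes these cases.
We may therefore assume that both groups are non-elementary.

\subsection{One-ended marked pairs}\label{ss:one}

Suppose that both marked pairs are one-ended. Compute maximal trees $T,T'$, with placed tuples, by Proposition
\ref{find}. Label each orbit of black vertices (A) or (B) by Lemma \ref{label}. Call an invariant set of black
vertices \emph{admissible} if it contains all those labelled (B).

Let $\Theta$ be admissible. The edges of $T_\Theta$ at a cluster have virtually cyclic stabilizers. By (R4), (ii) and
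(R3), the stabilizer of the cluster is a hyperbolic group. We can compute a finite presentation for it, by Lemmas
\ref{semi} and \ref{enum}. We regard the $h_j$ as placed in the vertex groups of $T_\Theta/G$.

For each $j$ and each vertex $v'$ of $T'_{\Theta'}/G'$ not coming from $\Theta'$, define a finite list of
\emph{targets}. These are tuples in $G'_{v'}$ that are conjugate to $h'_j$ in $G'$. If $v'$ is peripheral, use the
list of Lemma \ref{conj}. If $v'$ is a cluster, compute a ball of $G'_{v'}$ into which every finite subgroup is
conjugate. The targets are the tuples in this ball that are conjugate to $h'_j$ in $G'$, and the placed conjugate of
$h'_j$ if it is placed at $v'$.

A \emph{scheme} consists of the following choices.
\begin{itemize}
\item Admissible sets $\Theta,\Theta'$, and a type-preserving graph isomorphism
$\mu\colon T_\Theta/G\to T'_{\Theta'}/G'$.
\item For each vertex $v$ from $\Theta$, a candidate $(\phi_v,\psi_v)$ from the list that Proposition \ref{list}(2)
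gives for the rigid marked pairs at $v$ and $\mu v$. We require $\h_v$ and $\h'_{\mu v}$ to involve the same indices.
\item For each edge $e$ with no endpoint from $\Theta$, an isomorphism $\phi_e\colon G_e\to G'_{\mu e}$ from the list
of Lemma \ref{semi}. Such an edge meets a cluster, so its group is virtually cyclic.
\item For each $h_j$ placed at a vertex $v$ not from $\Theta$, a target $k_j$ at $\mu v$.
\end{itemize}
There are finitely many schemes, and we can list them. A scheme is \emph{valid} if it satisfies two conditions.
\begin{itemize}
\item[(V1)] At each vertex $v$ from $\Theta$, the candidate is genuine. It sends each $h_j$ placed at $v$ to a
$G'$-conjugate of $h'_j$, and each incident edge group $G_e$ to a $G'_{\mu v}$-conjugate of $G'_{\mu e}$. By (R1), this
defines $\phi_e\colon G_e\to G'_{\mu e}$ up to conjugation.
\item[(V2)] At each other vertex $v$, some isomorphism $\phi_v\colon G_v\to G'_{\mu v}$ makes $\phi_vi_e$ conjugate to
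$i_{\mu e}\phi_e$ for each edge $e$ at $v$, and sends each $h_j$ placed at $v$ to a conjugate of $k_j$.
\end{itemize}

\begin{lem}
The marked pairs are isomorphic if and only if some scheme is valid.
\end{lem}

\begin{proof}
A valid scheme gives an isomorphism $G\to G'$ by Lemma \ref{bass}. It respects the markings by construction, and the
peripheral subgroups because $\mu$ preserves types.

Conversely, use an isomorphism to identify the two marked pairs. By Propositions \ref{cross}(3) and \ref{unique}(1),
the stabilizer of a vertex labelled (B) in either tree is a black stabilizer in both. Let $\Theta$ and $\Theta'$
consist of the vertices with these stabilizers. They are admissible, and $T_\Theta\cong T'_{\Theta'}$ by Proposition
\ref{unique}(2). Lemma \ref{bass} gives $\mu$, $\phi_v$ and $\phi_e$, and we are free to compose each of the last two
with inner automorphisms. For $v\in\Theta$, both $\Inc_v$ and $\h_v$ can be read from $T_\Theta$. So $\phi_v$ is an
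isomorphism of marked pairs, and we may take it in our list.

It remains to see that $\phi_v(h_j)$ is conjugate in $G'_{\mu v}$ to a target, when $h_j$ is placed at a vertex $v$ not
from $\Theta$. This is clear if $v$ is peripheral or $\langle h_j\rangle$ is finite. Otherwise $\langle h'_j\rangle$ is
infinite and non-parabolic, and fixes a cluster. It cannot have been placed at a vertex of $\Theta'$, since it would then
fix no other vertex. So it was placed at a cluster. By (i) it fixes only that cluster, so the placed tuple is conjugate to
$\phi_v(h_j)$ in $G'_{\mu v}$.
\end{proof}

Invalidity of a scheme is semi-decidable. On one hand, we try to show that a candidate is not genuine, by Proposition
\ref{list}(3). In parallel, we proceed as if all candidates were genuine, and search for conjugators and words expressing
each $\phi_v(G_e)$ inside an incident edge group of $G'_{\mu v}$. If the candidates are genuine, this search ends and gives
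the $\phi_e$. The rest of (V1) is then decidable by Lemma \ref{conj}. Condition (V2) is an instance of the marked
isomorphism problem, in $\cC$ or in hyperbolic groups, so it is decidable by (1) and Theorem \ref{hyp}. A negative answer in
this second process proves invalidity whether or not the candidates are genuine.

Thus non-isomorphism is semi-decidable. So is isomorphism, and the one-ended case is solved.

\subsection{The general case}

Here we follow the use of slide moves in \cite{DG11}. By Dunwoody's accessibility theorem \cite{Du}, $G$ has a reduced
relative splitting $\Lambda$ over finite groups with the following property. If conjugates of the $P_i$ and $h_j$ are placed
in vertex groups, then each vertex group, with what is placed in it, is a one-ended marked pair. (It is a pair by (R4).)
\emph{Reduced} means that no edge with distinct endpoints has a surjective attaching map.

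We can find such a $\Lambda$ by enumeration. The vertex groups come with finite presentations, and one-endedness is
semi-decidable. For non-elementary vertex groups this is Proposition \ref{find}. An elementary one is one-ended exactly when it
is finite, peripheral, or virtually cyclic with an infinite marked subgroup. Find $\Lambda'$ for $G'$ in the same way.

Consider two kinds of moves on a graph of groups with placed tuples. Let $f$ be an oriented edge with origin $v$.
\begin{itemize}
\item Suppose that $e\ne f,\bar f$ has origin $v$, and that $i_e$ is conjugate in $G_v$ to $i_f\rho$ for an injection
$\rho\colon G_e\to G_f$. Slide $e$ along $f$, replacing $i_e$ by $i_{\bar f}\rho$.
\item Suppose that a tuple placed at $v$ is conjugate in $G_v$ to $i_f(t)$ for a tuple $t$ in $G_f$. Replace it by
$i_{\bar f}(t)$.
\end{itemize}
These moves preserve the marked pair up to isomorphism, and Lemma \ref{conj} decides when they are possible. They do not change
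the vertex groups or the edge groups. Every attaching map they produce is an original attaching map composed with an injection
between edge groups. Every tuple they produce lies in the image of an original attaching map. So only finitely many graphs of
groups with placed tuples can be reached from $\Lambda$, and we can list them.

Suppose that the marked pairs are isomorphic. Under an identification, the trees of $\Lambda$ and $\Lambda'$ have the same
elliptic subgroups, by one-endedness of the vertex groups. They are reduced and have finite edge stabilizers, so they are
related by slides \cite[Theorem 7.2]{GL07}. Two placements of a tuple are related by moves of the second kind, along a path that
the tuple fixes. Hence the marked pairs are isomorphic if and only if some member of our list admits data $(\mu,\phi_v,\phi_e)$
to $\Lambda'$, as in Lemma \ref{bass}, in which each $\phi_v$ respects the peripheral subgroups and the placed tuples.

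There are finitely many choices for $\mu$ and the $\phi_e$. For each choice, the existence of $\phi_v$ is a marked isomorphism
problem for one-ended marked pairs, once the incident edge groups are added to the markings. It is decidable by the preceding
cases. This proves (1)$\Rightarrow$(3). \qed

\section{Virtually polycyclic groups}\label{s:poly}

Virtually polycyclic groups have computable orders \cite{BCRS}. We use the following theorem.

\begin{thm}[Segal \cite{Seg}]\label{segal}
The isomorphism problem is solvable for virtually polycyclic groups. Moreover, given such a group, elements $a_i,b_i$, and
finitely generated subgroups $A_j,B_j$, finitely many of each, one can decide whether some automorphism sends every $a_i$ to
$b_i$ and every $A_j$ onto $B_j$.
\end{thm}

The theorem does not allow a separate conjugator for each tuple, but a wreath product supplies these.

\begin{prop}\label{wreath}
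The marked isomorphism problem is solvable for virtually polycyclic groups.
\end{prop}

\begin{proof}
By the first part of Theorem \ref{segal} and a search, we may assume that both markings lie in the same nontrivial group $P$.
Index their tuples by $\mathbb Z/k$, with $k\ge1$. Let $W=P^k\rtimes\langle t\rangle$, where $t$ has order $k$ and
$t\iota_j(p)t^{-1}=\iota_{j+1}(p)$ for the inclusions $\iota_j$ of the factors. This group is virtually polycyclic. So we can
decide whether it has an automorphism $\beta$ that preserves every $\iota_j(P)$ and sends $\iota_j(h_j)$ to $\iota_j(h'_j)$ for
all $j$. We claim that this is the question asked.

If $\alpha\in\mathrm{Aut}(P)$ and $p_j\alpha(h_j)p_j^{-1}=h'_j$, apply $\alpha$ to each factor, fix $t$, and then conjugate by
$(p_j)_j\in P^k$. This gives $\beta$.

Conversely, given $\beta$, write $\beta\iota_j=\iota_j\alpha_j$. The element $\beta(t)$ conjugates each $\iota_j(P)$ to
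$\iota_{j+1}(P)$, so $\beta(t)=(b_j)_j\,t$ with $b_j\in P$. It follows that $\alpha_{j+1}=\ad_{b_{j+1}}\circ\alpha_j$. Thus the
$\alpha_j$ differ by inner automorphisms, and $\alpha_0(h_j)$ is conjugate to $h'_j$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
Discard the virtually cyclic peripheral subgroups, by (R3). By (R2), a virtually polycyclic subgroup that is not virtually
cyclic is parabolic. So $\cP$ is now the set of maximal subgroups of this kind, and every isomorphism of groups is an
isomorphism of pairs. Dahmani and Guirardel showed that generators and presentations for these peripheral subgroups can be
computed from a presentation of $G$ (\cite{DG13}, \cite[\S6]{DG18}). Now apply Proposition \ref{wreath} and the implication
(1)$\Rightarrow$(3) of Theorem \ref{main}.
\end{proof}

\section{Necessity of the peripheral problem}\label{s:conv}

We prove (2)$\Rightarrow$(1) in Theorem \ref{main}, by encoding a marked group $(P,\h)$ in an unmarked pair. Let $(P',\h')$ be a
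second marked group. Using the word problem, check that corresponding tuples have their trivial entries and their repeated
entries in the same positions; if not, the answer is no. Delete trivial entries, repetitions and empty tuples.

Let $A=P*\langle x_1\rangle*\dots*\langle x_k\rangle$, with each $x_j$ of order $7$. Let $w_1,\dots,w_m$ list the following
elements in a fixed order: $sx_j$ for each entry $s$ of each $h_j$, and $u_j=sx_jsx_j^2sx_j^3$ for the first entry $s$ of each
$h_j$. By normal forms, the groups $\langle w_i\rangle$ are maximal loxodromic in the pair formed by $A$ and the conjugates of
$P$, and they are pairwise non-conjugate.

Fix the hyperbolic triangle group $L=\langle a,b\mid a^3,b^5,(ab)^7\rangle$. It has property FA, by Serre's lemma. It has no
involutions, so a maximal infinite cyclic subgroup $\langle l\rangle$ is malnormal; we fix one. For each $i$, amalgamate $i$
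copies of $L$ to $A$ along $l=w_i$. The resulting group $G$ is hyperbolic relative to $P$, by \cite[Theorem 0.1]{Da03} and (R3).
Build $G'$ from $(P',\h')$ in the same way. We claim that the two pairs are isomorphic if and only if the marked groups are.

Suppose that $\alpha\colon P\to P'$ is an isomorphism with $\alpha(h_j)=p_jh'_jp_j^{-1}$. Extend it to $A$ by
$x_j\mapsto p_jx'_jp_j^{-1}$. Each $w_i$ goes to a conjugate of $w'_i$, so Lemma \ref{bass} gives an isomorphism of pairs.

Conversely, let $\Phi\colon G\to G'$ be an isomorphism of pairs, and let $G$ act through $\Phi$ on the Bass--Serre tree of $G'$.
Each copy of $L$ is elliptic, and so is each $w_i$. The subgroup $P$ fixes a vertex in the orbit of that of $A'$, and its
nontrivial elements fix no edge. For an entry $s$ of $h_j$, the elements $s$, $x_j$ and $sx_j$ are elliptic, so they have a common
fixed vertex, which must be that of $P$. Hence $A$ is elliptic. The same holds for $\Phi^{-1}$, and no vertex stabilizer lies in
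another. So $\Phi$ matches the vertex stabilizers. After a conjugation, $\Phi(A)=A'$ and $\Phi(P)=P'$, and $\Phi$ matches the
conjugates of the copies of $L$.

By malnormality of $\langle l\rangle$, such a conjugate meets $A$ trivially unless its vertex is adjacent to that of $A$. In that
case it meets $A$ in an $A$-conjugate of some $\langle w_i\rangle$, and each of these conjugates arises exactly $i$ times. So
$\Phi(w_i)$ is conjugate in $A'$ to $(w'_i)^{\pm1}$ for every $i$.

Let $\alpha=\Phi|_P$. The element $\Phi(x_j)$ has finite order and is not parabolic, so it is conjugate to an element of a finite
free factor of $A'$. For each entry $s$ of $h_j$, the product $\alpha(s)\Phi(x_j)$ is conjugate to $(s'x'_j)^{\pm1}$, which has
cyclic syllable length two. By normal forms, $\Phi(x_j)=p_j(x'_j)^{e}p_j^{-1}$ for some $p_j\in P'$ and $e=\pm1$, and
$p_j^{-1}\alpha(s)p_j=(s')^{e}$ for all these $s$. If $e=-1$, the cyclic sequence of exponents of $x'_j$ in $\Phi(u_j)$ is
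$(-1,-2,-3)$. Modulo $7$ this is not a rotation of $(1,2,3)$ or of $(-3,-2,-1)$, so $\Phi(u_j)$ is not conjugate to
$(u'_j)^{\pm1}$. Hence $e=1$, and $\alpha(h_j)=p_jh'_jp_j^{-1}$ for all $j$. This proves the claim and completes the proof of
Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{Ad} S. I. Adian, The unsolvability of certain algorithmic problems in the theory of groups, \emph{Trudy Moskov. Mat. Obsc.} 6 (1957).
\bibitem{Bass} H. Bass, Covering theory for graphs of groups, \emph{J. Pure Appl. Algebra} 89 (1993).
\bibitem{BCRS} G. Baumslag, F. Cannonito, D. Robinson and D. Segal, The algorithmic theory of polycyclic-by-finite groups, \emph{J. Algebra} 142 (1991).
\bibitem{Be} M. Bestvina, Degenerations of the hyperbolic space, \emph{Duke Math. J.} 56 (1988).
\bibitem{Bo95} B. H. Bowditch, Geometrical finiteness with variable negative curvature, \emph{Duke Math. J.} 77 (1995).
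\bibitem{Bo12} B. H. Bowditch, Relatively hyperbolic groups, \emph{Internat. J. Algebra Comput.} 22 (2012).
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer.
\bibitem{CM} M. Culler and J. Morgan, Group actions on $\R$-trees, \emph{Proc. London Math. Soc.} 55 (1987).
\bibitem{Da03} F. Dahmani, Combination of convergence groups, \emph{Geom. Topol.} 7 (2003).
\bibitem{Da08} F. Dahmani, Finding relative hyperbolic structures, \emph{Bull. London Math. Soc.} 40 (2008).
\bibitem{DGr} F. Dahmani and D. Groves, The isomorphism problem for toral relatively hyperbolic groups, \emph{Publ. Math. IH\'ES} 107 (2008).
\bibitem{DG11} F. Dahmani and V. Guirardel, The isomorphism problem for all hyperbolic groups, \emph{Geom. Funct. Anal.} 21 (2011); arXiv:1002.2590.
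\bibitem{DG13} F. Dahmani and V. Guirardel, Presenting parabolic subgroups, \emph{Algebr. Geom. Topol.} 13 (2013).
\bibitem{DG18} F. Dahmani and V. Guirardel, Recognizing a relatively hyperbolic group by its Dehn fillings, \emph{Duke Math. J.} 167 (2018); arXiv:1506.03233.
\bibitem{DT} F. Dahmani and N. Touikan, Deciding isomorphy using Dehn fillings, the splitting case, \emph{Invent. Math.} 215 (2019); arXiv:1311.3937.
\bibitem{Du} M. Dunwoody, The accessibility of finitely presented groups, \emph{Invent. Math.} 81 (1985).
\bibitem{FP} K. Fujiwara and P. Papasoglu, JSJ-decompositions of finitely presented groups and complexes of groups, \emph{Geom. Funct. Anal.} 16 (2006).
\bibitem{GM} D. Groves and J. Manning, Dehn filling in relatively hyperbolic groups, \emph{Israel J. Math.} 168 (2008).
\bibitem{Gu} V. Guirardel, C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres, \emph{Ann. Sci. \'Ec. Norm. Sup.} 38 (2005).
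\bibitem{GL07} V. Guirardel and G. Levitt, Deformation spaces of trees, \emph{Groups Geom. Dyn.} 1 (2007).
\bibitem{GL15} V. Guirardel and G. Levitt, Splittings and automorphisms of relatively hyperbolic groups, \emph{Groups Geom. Dyn.} 9 (2015); arXiv:1212.1434.
\bibitem{GL17} V. Guirardel and G. Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).
\bibitem{Hr} G. C. Hruska, Relative hyperbolicity and relative quasiconvexity for countable groups, \emph{Algebr. Geom. Topol.} 10 (2010).
\bibitem{HK} G. C. Hruska and B. Kleiner, Hadamard spaces with isolated flats, \emph{Geom. Topol.} 9 (2005).
\bibitem{Ol} Y. Ollivier, Sharp phase transition theorems for hyperbolicity of random groups, \emph{Geom. Funct. Anal.} 14 (2004).
\bibitem{OAI} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, September 2026, github.com/openai/math.
\bibitem{Os} D. Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, \emph{Mem. Amer. Math. Soc.} 179 (2006).
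\bibitem{Os2} D. Osin, Elementary subgroups of relatively hyperbolic groups and bounded generation, \emph{Internat. J. Algebra Comput.} 16 (2006).
\bibitem{Pap} P. Papasoglu, An algorithm detecting hyperbolic groups, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 25 (1996).
\bibitem{Pau} F. Paulin, Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels, \emph{Invent. Math.} 94 (1988); Outer automorphisms of hyperbolic groups and small actions on $\R$-trees, in \emph{Arboreal group theory}, Springer, 1991.
\bibitem{Ra} M. O. Rabin, Recursive unsolvability of group theoretic problems, \emph{Ann. of Math.} 67 (1958).
\bibitem{Seg} D. Segal, Decidable properties of polycyclic groups, \emph{Proc. London Math. Soc.} 61 (1990).
\bibitem{Sel} Z. Sela, The isomorphism problem for hyperbolic groups I, \emph{Ann. of Math.} 141 (1995).
\bibitem{To} N. Touikan, On the one-endedness of graphs of groups, \emph{Pacific J. Math.} 278 (2015).
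\bibitem{Wi} H. Wilton, One-ended subgroups of graphs of free groups with cyclic edge groups, \emph{Geom. Topol.} 16 (2012).
\end{thebibliography}

\end{document}
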